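\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\bG}{\mathbf G}\newcommand{\bP}{\mathbf P}\newcommand{\bB}{\mathbf B}\newcommand{\bE}{\mathbf E}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fM}{\mathfrak M}\newcommand{\fX}{\mathfrak X}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Hom}{\mathrm{Hom}}
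\newcommand{\End}{\mathrm{End}}\newcommand{\Ann}{\mathrm{Ann}}\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\an}{\mathrm{an}}\newcommand{\rig}{\mathrm{rig}}\newcommand{\ord}{\mathrm{ord}}
\newcommand{\td}{\mathrm{td}}\newcommand{\Sh}{\mathrm{Sh}}

\begin{document}
\title{\textbf{Hecke eigenspaces of definite unitary groups determine\\ the local Galois representation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be a finite extension of $\Q_p$, and let $\Pi_\infty$ be the patched Banach representation of $\GL_n(L)$ attached to a definite unitary group. We assume that the CM field contains an imaginary quadratic field split at $p$. We show that, at every smooth point of the patched deformation space, a non-zero locally analytic eigenspace of $\Pi_\infty$ determines the local Galois representation. For $L=\Q_p$ and generic semistable representations, He proved this when all refinements are non-critical and $N^2=0$. We allow any monodromy, any Hodge filtration and any $L$, and the representation need not be de Rham. The proof applies Scholze's functor to the eigenspace. The flatness and non-vanishing that this requires are obtained by counting nilpotent Higgs fields on the Fargues--Fontaine curve.
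\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to remove the restriction on the monodromy from the local-global theorem of He \cite{He}, and with it the non-critical hypothesis and the restriction to $\Q_p$.

Let $L$ be a finite extension of $\Q_p$, let $n\geq2$ and put $G:=\GL_n(L)$. The locally algebraic representation of $G$ attached to a regular de Rham representation of $\Gal_L$ remembers the Weil--Deligne representation and the Hodge--Tate weights, but not the Hodge filtration. One looks for the filtration in the unitary representation $\Pi_\infty$ of \cite{CEG}, which carries an action of the patched deformation ring $R_\infty$. A point $x$ of $\fX_\infty:=(\Spf R_\infty)^{\rig}$ gives a representation $\rho_x$ of $\Gal_L$ and an admissible Banach representation $\Pi_x:=\Pi_\infty[\fm_x]$ of $G$. The question is whether the locally analytic vectors $\Pi_x^{\an}$ determine $\rho_x$. For $L=\Q_p$ and $n\geq 3$, the following cases have been studied.
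\begin{itemize}
\item[(1)] (\textit{No monodromy.}) Ding \cite{Ding} gave a positive answer for generic non-critical crystabelline representations. Breuil--Ding \cite{BD25} removed the non-critical hypothesis in the crystalline case. See \cite{He2} for potentially crystalline representations.
\item[(2)] (\textit{Maximal monodromy.}) The case $n=3$ is the subject of \cite{BD20}. For general $n$, Qian \cite{Qian} computed the extension groups in which the $\mathcal L$-invariants should live.
\item[(3)] (\textit{Semistable representations.}) Let $l_1,\dots,l_s$ be the sizes of the Jordan blocks of the monodromy. He \cite{He} gave a positive answer when $\rho_x$ is generic and non-critical and $\max_il_i\leq2$.
\end{itemize}
For $L\neq\Q_p$ and $\rho_x$ crystalline, the method of \cite{Ding,BD25} recovers the Hodge filtration at each embedding separately. Recovering $\rho_x$ itself is described in \cite[\S1]{BD25} as open even for $n=2$.

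\subsection{Main results}

We work under Hypothesis \ref{hyp}. Its conditions are all part of the setting of \cite{CEG}, except that we also ask the CM field to contain an imaginary quadratic field in which $p$ splits.

Let $D$ be the division algebra over $L$ of invariant $1/n$. A representation $\Pi$ of $G$ descends along the Gross--Hopkins period map to a sheaf $\cF_\Pi$ on $\bP^{n-1}$. Its cohomology groups $\cS^i(\Pi)$ are representations of $W_L\times D^\times$ (Section \ref{functor}). We write $\rho^\natural$ for a certain Tate twist of $\rho$ or of its dual. Which one it is depends only on normalizations (Section \ref{finite}), and $\rho^\natural$ determines $\rho$.

\begin{thm}[Theorem \ref{main}]\label{intro}
Let $x\in\fX_\infty(E)$ be a smooth point with $\Pi_x\neq0$.
\begin{itemize}
\item[(1)] There are a non-zero admissible Banach representation $J_x$ of $D^\times$ and a $W_L\times D^\times$-equivariant isomorphism
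\[\cS^{n-1}(\Pi_x^{\an})\cong\rho_x^\natural\otimes_EJ_x^{\an}.\]
\item[(2)] Let $x'$ be a second smooth point, possibly for other global data with the same $n$ and $L$. If $\Pi_x^{\an}\cong\Pi_{x'}^{\an}$, then $\rho_x\cong\rho_{x'}$.
\end{itemize}
\end{thm}

We express (2) by saying that $\Pi_x^{\an}$ \textit{determines} $\rho_x$.

\begin{cor}[Corollary \ref{semistable}]
In the setting of \cite{CEG}, under Hypothesis \ref{hyp}, a non-zero $\Pi_x^{\an}$ determines $\rho_x$ whenever $\Hom_{\Gal_L}(\rho_x,\rho_x(1))=0$. This includes all generic semistable representations in the sense of \cite{He}, with arbitrary $l_1,\dots,l_s$ and arbitrary Hodge filtration.
\end{cor}

\begin{cor}[Corollary \ref{global}]
Under Hypothesis \ref{hyp}, let $\rho$ be an automorphic Galois representation for the definite unitary group. The locally analytic vectors of its Hecke eigenspace in completed cohomology determine $\rho|_{\Gal_L}$.
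\end{cor}

\subsection{Strategy}

Scholze \cite{Sch} constructed $\cS^i$ and, for $n=2$, proved its compatibility with completed cohomology and with patching; see \cite{Pas} for Banach representations. Liu \cite{Liu} and Liu--Qian \cite{LQ} treated general $n$ and recovered a multiplicity-free residual representation, \textit{assuming} flatness over the Hecke algebra. We follow this route. Section \ref{patchsec} shows that $\cS^{n-1}$ turns the patched module into $(\rho^\square)^\natural\otimes_{R_\infty}N_\infty$, where $\rho^\square$ is the universal lifting. Two problems remain: the functor must commute with specialization at $x$, and the fibre of $N_\infty$ at $x$ must be non-zero.

Both are solved by a bound for Gelfand--Kirillov dimensions, which we need for $G$ and for $D^\times$ (Theorem \ref{bound}). That such a bound yields flatness is an observation of Gee--Newton \cite{GN}. The idea of deriving it from an infinitesimal character is due to Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS2}, and Sorgdrager \cite{Sor} obtained the sharp bound for $n=2$ from Casimir operators. In our proof the Casimir operators become the Hitchin map on the Fargues--Fontaine curve. Non-vanishing then follows from a theorem of Izumi and Rees.

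\begin{rmk}
\begin{itemize}
\item[(1)] We do not construct an explicit finite length subrepresentation of $\Pi_x^{\an}$ that determines $\rho_x$, as is hoped for in \cite{He}. Nor do we show that $\Pi_x$ depends only on $\rho_x$.
\item[(2)] We expect Theorem \ref{intro} (2) to hold at singular points too, but cannot prove it. Automorphic points are never singular.
\item[(3)] The condition on the CM field $F$ does not restrict the local residual representation. Any globalization in \cite[\S2.1]{CEG} satisfies it after base change to $FF_0$, for a sufficiently disjoint imaginary quadratic field $F_0$ split at $p$.
\end{itemize}
\end{rmk}

\section{Preliminaries}

\subsection{General notation}

Let $p>2$. Let $E$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. Put
\[d_L:=[L:\Q_p],\qquad d:=d_L\,n(n-1)/2.\]
The letter $\fg$ denotes either $\mathrm M_n(L)$ or $D$, viewed also as a Lie algebra over $\Q_p$. Let $\cO_\fg$ be its standard maximal order, $\Gamma:=\cO_\fg^\times$ and $H:=\exp(p^2\cO_\fg)$. Fix a $\Z_p$-basis $(\xi_v)$ of $p^2\cO_\fg$, and let $(\xi_v^*)$ be the dual basis of $\fg$ for the form $\mathrm{Tr}_{L/\Q_p}\mathrm{trd}(ab)$. The letter $V$ runs through the irreducible $\Q_p$-algebraic representations of $\fg^\times$ over $E$. They are indexed by the same highest weights for both choices of $\fg$.

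Throughout, $R$ is a complete noetherian local $\cO$-algebra with residue field $k$, and $S,Q$ are power series rings over $\cO$. We write $\lg$ for length and $(-)^\vee$ for the Pontryagin dual.

Let $\fM$ be the maximal ideal of $R[[H]]$. The \textit{dimension} of a finitely generated $R[[H]]$-module $M$ is the degree of the polynomial which equals $\lg(M/\fM^jM)$ for $j\gg0$. It does not change if $R$ is replaced by a ring $S\to R$ such that $M$ is finitely generated over $S[[H]]$. Filtering by powers of $t\in\fm_R$ gives
\begin{equation}\label{krull}
\dim M\leq\dim M/tM+1.
\end{equation}
The graded ring of $S[[H]]$ is a commutative polynomial ring. Hence $S[[H]]$ is an Auslander regular domain with noetherian Rees ring, grade equals codimension, and multiplicities are additive (see \cite{LvO}).

If $M$ is finitely generated over $Q[[\Gamma]]=\cO[[\Z_p^a\times\Gamma]]$, put $M^{\rig}:=D(\Z_p^a\times\Gamma,E)\otimes_{Q[[\Gamma]]}M$, where $D(-,E)$ is the locally analytic distribution algebra \cite{ST}. We use the same notation with $H$ in place of $\Gamma$. If $M$ is an $R[[\Gamma]]$-module, $M^{\rig}$ is the same for all $Q\to R$ over which $M$ is finitely generated \cite[\S3.1]{BHS}. In particular $\cO((\Spf R)^{\rig})$ acts on it.

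\subsection{Regular sequences and supports}

The first lemma is a form of \cite[Proposition A.30]{GN}.

\begin{lem}\label{regular}
Let $S\to R$ be a local map and $M\neq0$ an $R[[H]]$-module which is finite free over $S[[H]]$. If $t_1,\dots,t_e\in\fm_R$ satisfy $\dim M/(t_1,\dots,t_e)M\leq\dim M-e$, they form an $M$-regular sequence.
\end{lem}
\begin{proof}
By (\ref{krull}), $M_i:=M/(t_1,\dots,t_i)M$ has codimension $i$ over $S[[H]]$. Suppose that it has projective dimension at most $i$. Then it is Cohen--Macaulay, so it has no non-zero submodule of smaller dimension. The kernel and cokernel of $t_{i+1}$ on $M_i$ have the same multiplicity in dimension $\dim M_i$, and that of the cokernel is $0$. So the kernel vanishes, and $M_{i+1}$ has projective dimension at most $i+1$.
\end{proof}

\begin{lem}\label{izumi}
Let $R$ be a domain of dimension $e$, and $\fq$ a prime such that $R/\fq$ is finite and flat over $\cO$. For every finitely generated $R[[H]]$-module $M$ we have $\dim M/\fq M\geq\dim M-e+1$.
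\end{lem}
\begin{proof}
Below, $c$ denotes constants depending only on $R$ and $\fq$. We show that every finite $R$-module $N$ killed by $\fm_R^j$ satisfies
\begin{equation}\label{length}
\lg N\leq c\,j^{e-1}\lg(N/\fq N).
\end{equation}
The lemma follows by taking $N=M/\fM^jM$.

Let $\cO'$ be the normalization of $R/\fq$, with valuation $v$, and put $\lambda:=\lg_{\cO'}(N\otimes_R\cO')\leq c\lg(N/\fq N)$. The minimal number $g$ of generators of $N$ is at most $\lambda$. A presentation matrix of $N$ has a $g\times g$ submatrix $\Phi$ whose determinant $f$ satisfies $v(f)=\lambda$, and $N$ is a quotient of $R^g/\Phi R^g$.

Let $A\subseteq R$ be a power series ring over $\cO$ over which $R$ is finite. The finitely many extensions of the $\fm_A$-adic valuation $\ord_A$ to $\mathrm{Frac}\,R$ are divisorial valuations centred on $\fm_R$. The Izumi--Rees theorem \cite{Rees} says that on a complete local domain each such valuation is bounded by a constant multiple of any other. Comparing with the Rees valuations of $\fm_R$, we get
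\[\ord_A(\mathrm N_{R/A}f)\leq c\lim_i\ord_{\fm_R}(f^i)/i\leq c\,v(f)=c\lambda.\]
Fix a free $A$-submodule $R_0\subseteq R$ and $0\neq a\in A$ with $aR\subseteq R_0$. Then $R^g/\Phi R^g$ is an extension of a quotient of $(R/R_0)^g$ by a quotient of $N':=R_0^g/a\Phi R_0^g$. As $R/R_0$ is a torsion $A$-module, the former contributes at most $cgj^{e-1}$ to $\lg N$. The module $N'$ has a square presentation over $A$. So it is zero or Cohen--Macaulay of dimension $e-1$, with multiplicity $\ord_A\det(a\Phi\,|\,R_0^g)\leq c\lambda$. Using a minimal reduction of $\fm_A$, after extending the residue field, we get $\lg(N'/\fm_A^jN')\leq c\lambda j^{e-1}$. This proves (\ref{length}).
\end{proof}

\begin{pro}\label{support}
Let $M$ be as in Lemma \ref{regular}. Assume $\dim M=\dim R+d$ and $\dim M/\fm_RM\leq d$. If a maximal ideal $\fm_x$ of $R[1/p]$ contains $\Ann_RM$, then $M\otimes_Rk(x)\neq0$.
\end{pro}
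\begin{proof}
Let $\fq$ be the preimage of $\fm_x$ in $R$, and $\fq_0\subseteq\fq$ a prime minimal over $\Ann_RM$. Choose $r\in R$ whose image in $R/\Ann_RM$ has annihilator $\fq_0$. Then $rM$ is a quotient of $M/\fq_0M$ and a non-zero submodule of a free $S[[H]]$-module. Hence $\dim M/\fq_0M=\dim M$, and Lemma \ref{izumi} for $R/\fq_0$ gives $\dim M/\fq M\geq d+1$. If $(M/\fq M)[1/p]$ were zero, a power of $\fm_R$ would kill $M/\fq M$, whose dimension would then be at most $d$.
\end{proof}

\subsection{Locally algebraic types}

Let $M$ be finite projective over $S[[\Gamma]]$. For a finite-dimensional locally algebraic representation $\tau$ of $\Gamma$, choose a stable lattice $\tau^\circ$ and put $M(\tau):=(M\otimes_\cO\tau^\circ)_\Gamma$. This is a finite free $S$-module. The next lemma is the density argument of \cite{EP,DPS1}.

\begin{lem}\label{capture}
Let $\sigma\neq0$ be a finite-dimensional smooth representation of $\Gamma$. An endomorphism of $M$, or of $M^{\rig}$, which induces zero on the $(\sigma\otimes V)$-coinvariants for all $V$ is zero.
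\end{lem}
\begin{proof}
Since $M\subseteq M^{\rig}$ and $M$ is projective, it suffices to see that the matrix coefficients of the $\sigma\otimes V$ span a dense subspace of $\mathcal C^{\an}(\Gamma,E)$. Polynomial functions are dense by Amice's theorem, so the closure of the span is an ideal. It contains the matrix coefficients of $\sigma$, which are locally constant and have no common zero.
\end{proof}

\section{Nilpotent Higgs fields and infinitesimal characters}

\subsection{Higgs fields on the Fargues--Fontaine curve}

In this subsection, \textit{field} means an algebraically closed field of characteristic $p$, complete for a non-trivial rank one valuation and containing a fixed such field $C_0$. We write $\td(C'/C)$ for the transcendence degree of the residue extension. It is additive in towers.

We use the following facts from \cite{FF}. Let $X_C$ be the Fargues--Fontaine curve for $L$ and $C$. Its vector bundles are sums of the bundles $\cO(\lambda)$. Let $\cL$ be the pull-back of $\cO(1)$ from the curve for $\Q_p$. It has degree $d_L$, and $H^0(X_C,\cL)=L\otimes_{\Q_p}\bB_C^{\varphi=p}$. The map $\varepsilon\mapsto\log[\varepsilon]$ is a bijection $1+\fm_C\to\bB_C^{\varphi=p}$. Let $\cE$ be the semistable bundle of rank $n$ and slope $0$ or $\pm1/n$ with $\End(\cE)=\fg$. Then Higgs fields $\cE\to\cE\otimes\cL$ are the elements of $\fg\otimes_{\Q_p}\bB_C^{\varphi=p}$.

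The hypercohomology groups of a bounded complex of coherent sheaves on $X_C$, as functors on extensions of $C$, are Banach--Colmez spaces. The alternating sum of their dimensions is the degree of the complex \cite{LB}.

\begin{lem}\label{BC}
Let $\mathbb V$ be a Banach--Colmez space of dimension $h$ over a field $A$. A point $u\in\mathbb V(\Omega)$ has a smallest field of definition $A(u)\subseteq\Omega$, and $\td(A(u)/A)\leq h$. Equality holds for suitable $\Omega$ and $u$; we then call $u$ generic.
\end{lem}
\begin{proof}
Fix an untilt of $A$. By definition, $\mathbb V$ is the quotient by some $\Q_p^b$ of an extension of $\mathbb G_a^h$ by some $\Q_p^a$. Lift $u$ to this extension and take its image in $(\Omega^\sharp)^h$. Then $u$ is defined over a subfield exactly when the $h$ coordinates lie in the untilt of that subfield. Tilting preserves residue fields, which gives the inequality. A Gauss point gives equality.
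\end{proof}

The following count is modelled on the classical computation of the dimension of the global nilpotent cone (see \cite{CL}).

\begin{pro}\label{higgs}
Let $\theta=\sum_v\xi_v^*\otimes\log[\varepsilon_v]$ be a nilpotent Higgs field on $\cE$, and let $C$ be the smallest field containing the $\varepsilon_v$. Then $\td(C/C_0)\leq d$.
\end{pro}
\begin{proof}
For $0\leq i\leq n$, the bundle $\cE_i:=\cE/\ker\theta^i$ carries an induced Higgs field, and $\cE_n=0$. The kernel $\cG_i$ of $\cE_i\to\cE_{i+1}$ has zero Higgs field, and $\theta$ induces an injection
\begin{equation}\label{inj}
\cG_{i+1}\otimes\cL^{-1}\hookrightarrow\cG_i.
\end{equation}
Put $r_i:=\mathrm{rk}\,\cG_i$ and $n_i:=\mathrm{rk}\,\cE_i$. By descending induction we construct a field $\Omega_i\supseteq C$, a subfield $A_i\subseteq\Omega_i$, a Higgs bundle $\bE_i$ over $A_i$, and an isomorphism of Higgs bundles $\iota_i:\bE_i\to\cE_i$ over $\Omega_i$, with the following properties.
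\begin{itemize}
\item[(a)] $\td(A_i/C_0)-\td(\Omega_i/C)\leq d_L\sum_{j\geq i}r_jn_{j+1}$, both terms on the left being finite.
\item[(b)] If a subfield of an extension of $\Omega_i$ contains $A_i$ and $C$, and $\iota_i$ is defined over it, then it contains $\Omega_i$.
\end{itemize}
We start with $A_n=C_0$ and $\Omega_n=C$.

Suppose the data are given for $i+1$. Let $\cG$ be a bundle over $C_0$ with an isomorphism $\alpha_0:\cG\to\cG_i$ over $C$. Put $a:=\dim H^0(\mathcal End\,\cG)=\dim H^1(\mathcal End\,\cG)$. Let $\mathbb H^j$, of dimension $h^j$, be the hypercohomology of the complex
\[\mathcal Hom(\bE_{i+1},\cG)\longrightarrow\mathcal Hom(\bE_{i+1},\cG)\otimes\cL\]
over $A_{i+1}$, the map being composition with the Higgs field. Then $\mathbb H^1$ classifies the extensions of $\bE_{i+1}$ by $(\cG,0)$ as Higgs bundles, and $\mathbb H^0$ is the automorphism group of any such extension. We have $h^0-h^1+h^2=-d_Lr_in_{i+1}$. Over $\Omega_{i+1}$ we have $\mathbb H^2=H^1(\mathcal Hom(\cG_{i+1}\otimes\cL^{-1},\cG))$, which by (\ref{inj}) is a quotient of $H^1(\mathcal End\,\cG)$. Hence $h^2\leq a$ and
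\begin{equation}\label{euler}
h^1-h^0-a\leq d_Lr_in_{i+1}.
\end{equation}

The unipotent radical of $\mathrm{Aut}(\cG)$ is $1+\mathbb U$ for a Banach--Colmez space $\mathbb U$ of dimension $a$. Choose a generic point $g$ of it over $\Omega_{i+1}$ and put $\Omega':=\Omega_{i+1}(g)$. Through $\alpha_0g$ and $\iota_{i+1}$, the extension $\cE_i$ defines a class in $\mathbb H^1(\Omega')$. Let $A_i$ be its field of definition over $A_{i+1}$, and $\bE_i$ an extension over $A_i$ which represents it. Choose an isomorphism of extensions $\iota:\bE_i\to\cE_i$ over $\Omega'$ and a generic point $u$ of $\mathbb H^0$ over $\Omega'$. Put $\Omega_i:=\Omega'(u)$ and $\iota_i:=\iota u$.

By Lemma \ref{BC}, $\td(A_i/A_{i+1})\leq h^1$ and $\td(\Omega_i/\Omega_{i+1})=a+h^0$, so (a) follows from (\ref{euler}). Over a field as in (b), the maps $\iota_{i+1}$ and $\alpha_0g$ induced by $\iota_i$ are defined. So this field contains $\Omega_{i+1}$, and then $\Omega'$. Thus $u$ is defined over it, which proves (b).

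Finally take $i=0$. The bundle underlying $\bE_0$ has the same slopes as $\cE$, so it is isomorphic to $\cE$ over $A_0$. Since $\End(\cE)=\fg$ does not grow under field extension, $\iota_0$ is defined over $A_0$. Then so is $\theta$, that is, $C\subseteq A_0$. By (b), $\Omega_0=A_0$. Now (a) reads $\td(C/C_0)\leq d_L\sum_{i<j}r_ir_j\leq d$.
\end{proof}

\subsection{The dimension bound}

Let $Z(\fg)$ be the centre of the enveloping algebra of $\fg\otimes_{\Q_p}E$.

\begin{thm}\label{bound}
Let $M$ be a finitely generated $p$-torsion-free $Q[[H]]$-module. Assume that every $z\in Z(\fg)$ acts on $M^{\rig}$ as some function $\chi(z)\in\cO((\Spf Q)^{\rig})$. Then $\dim M/\fm_QM\leq d$.
\end{thm}

\begin{proof}
Put $\fn:=\fm_Q$ and $\delta:=\dim M/\fn M$. We may assume $\delta\geq1$. We will produce a nilpotent Higgs field whose field of definition has $\td\geq\delta$.

\smallskip\noindent\textit{Step 1: a lattice.} By the Artin--Rees lemma there is $c_0$ with $\fn^{j+c_0}M\cap pM\subseteq p\fn^jM$ for all $j$. Put $Q':=Q[p^{-1}\fn^{c_0+1}]$ and $M':=Q'M\subseteq M[1/p]$. We claim that $M/\fn M$ is a quotient of $\overline M:=M'/pM'$.

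It suffices to show that if $y=y_0+\sum_{b=1}^{b_0}p^{-b}y_b$ lies in $M$, with $y_b\in\fn^{bc_0+1}M$ for $b\geq0$, then $y\in\fn M$. If $b_0\geq1$, then $y_{b_0}\in pM$, so $p^{-1}y_{b_0}\in\fn^{(b_0-1)c_0+1}M$ can be absorbed in $y_{b_0-1}$. The claim follows by induction on $b_0$.

\smallskip\noindent\textit{Step 2: norms.} The module $M'$ is finitely generated over a polynomial ring over $Q[[H]]$. So there is $c\geq1$ with $\fM^{j+c}M'\cap pM'\subseteq p\fM^jM'$ for all $j$. For $0<s\leq1/(2c)$ and $y\in M'$, put
\[v_s(y):=\sup\Big\{r:\ y\in\sum\nolimits_{a,j\geq0,\ a+sj\geq r}p^a\fM^jM'\Big\}.\]
By the choice of $c$ we have $v_s(py)=v_s(y)+1$, so $p^{-v_s}$ extends to a seminorm on $M[1/p]$. For an operator $f$, let $v_s(f)$ be the largest $r$ such that $v_s(fy)\geq v_s(y)+r$ for all $y$.

Elements of $\fM$ have $v_s\geq s$, so the distribution algebra acts on the completion of $M[1/p]$. The image of $M^{\rig}$ in the completion is dense, so $z=\chi(z)$ there. Elements of $\fn^{c_0+1}$ have $v_s\geq1$. Therefore
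\begin{equation}\label{casimir}
\text{for each }z\in Z(\fg),\ v_s(z)\text{ is bounded below independently of }s.
\end{equation}
For $h\in\F_p[[H]]$, let $\nu(h)$ be the supremum of the $i$ such that $h\fM^j\overline M\subseteq\fM^{j+i}\overline M$ for all $j$. For $f\in\Z_p[[H]]$ with reduction $\bar f$ we have
\begin{equation}\label{compare}
\min\big(s\nu(\bar f),\,1-sc\big)\leq v_s(f)\leq s\nu(\bar f).
\end{equation}
The right inequality follows by reduction modulo $p$. For the left one, let $y\in\fM^jM'$ and $i\leq\nu(\bar f)$. Then $fy=y'+py''$ with $y'\in\fM^{j+i}M'$, and $y''\in\fM^{j-c}M'$ by the choice of $c$.

\smallskip\noindent\textit{Step 3: a commutative limit.} Let $\Z_p[\fg]$ be the group algebra of the abstract additive group $\fg$, with basis $(\gamma_\xi)_{\xi\in\fg}$. For $f=\sum a_\xi\gamma_\xi$ and $m\gg0$, put
\[f^{(m)}:=\sum a_\xi\exp(p^m\xi)\in\Z_p[H].\]
We use the same notation over $\F_p$ and $\Q_p$. By the Campbell--Hausdorff formula, $(ff')^{(m)}-f^{(m)}f'^{(m)}$ lies in the ideal generated by the $g^{p^{2m-m_0}}-1$ with $g\in H$, where $m_0$ depends only on $f$ and $f'$. Hence its reduction has $\nu\geq p^{2m-m_0}$. Moreover, for fixed $\sigma>0$ and $s=\sigma p^{-m}$, its valuation $v_s$ is at least $\min_{a\geq0}(a+\sigma p^{m-m_0-a})$, which tends to $\infty$ with $m$. So $f\mapsto f^{(m)}$ may be treated as multiplicative in the limits below.

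Let $h\in\F_p[\fg]$ and $\nu_m:=p^{-m}\nu(h^{(m)})$. Since $h^{(m+1)}=(h^p)^{(m)}$, we have $\nu_{m+1}\geq\min(\nu_m,p^{m-m_0-1})$. Thus
\[w(h):=\lim_m\nu_m\in[0,\infty]\]
exists, and $w(h^p)=pw(h)$. So $p^{-w}$ is a power-multiplicative seminorm on the perfect ring $\F_p[\fg]$.

An element $f\in\Q_p[\fg]\subseteq W(\F_p[\fg])[1/p]$ has an expansion $\sum_a[h_a]p^a$. Put $w_\sigma(f):=\min_a(a+\sigma w(h_a))$. We claim that, for all but countably many $\sigma$,
\begin{equation}\label{gauss}
\limsup_mv_{\sigma p^{-m}}(f^{(m)})\leq w_\sigma(f).
\end{equation}
We may assume that $f\in\Z_p[\fg]$, that $w_\sigma(f)$ is finite, and that the finite numbers among the $a+\sigma w(h_a)$ are distinct. Take an integer $b>w_\sigma(f)$ and lifts $f_a\in\Z_p[\fg]$ of $h_a^{1/p^b}$. Then $f\equiv\sum_{a<b}p^af_a^{p^b}$ modulo $p^b$. Apply the left half of (\ref{compare}) to $f_a$ and the right half to $f_a^{p^b}$. This shows that all limit points of $v_{\sigma p^{-m}}\big((f_a^{p^b})^{(m)}\big)$ lie between $\min(\sigma w(h_a),p^b)$ and $\sigma w(h_a)$. So a single term of the sum dominates for large $m$, and its valuation tends to $w_\sigma(f)$. This proves (\ref{gauss}).

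\smallskip\noindent\textit{Step 4: a point.} The module $\mathrm{gr}(M/\fn M)$ has dimension $\delta$ over $\F_p[Z_v]$, where $Z_v$ is the symbol of $\exp(\xi_v)-1$. Let $\mathfrak r$ be a homogeneous prime of dimension $\delta$ in its support. Put $y_v:=\gamma_{\xi_v}-1$, so that $w(y_v)\geq1$. Let $P\notin\mathfrak r$ be homogeneous. For large $m$, the symbol of $P(y)^{(m)}$ is $P(Z)^{p^m}$, which does not kill $\mathrm{gr}(M/\fn M)$. By Step 1 this gives $w(P(y))=\deg P$.

The multiplicative seminorms on $\F_p[\fg]$ bounded by $p^{-w}$ form a compact space, and $p^{-w}$ is their maximum \cite[Theorems 1.2.1 and 1.3.1]{Ber}. The polynomials $P$ above form a multiplicative set. By compactness, one of these seminorms satisfies $|P(y)|=p^{-\deg P}$ for all such $P$. It gives a map from $\F_p[\fg]$ to a complete valued field. Let $\varepsilon_v$ be the image of $\gamma_{\xi_v}$.

Adjoin a variable $T$ with the Gauss norm of radius $p^{-1}$, and let $C$ be the completed algebraic closure. Let $C_0\subseteq C$ be the completed algebraic closure of $\F_p((T))$. If a polynomial over $\F_p$ vanishes at the residues of the $(\varepsilon_v-1)/T$, all its homogeneous components lie in $\mathfrak r$. So these residues generate a field of transcendence degree at least $\delta$. By Proposition \ref{higgs}, it remains to show that $\theta:=\sum_v\xi_v^*\otimes\log[\varepsilon_v]$ is nilpotent.

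\smallskip\noindent\textit{Step 5: nilpotence.} For $\alpha\in L$ and $i\geq1$, put
\[\Psi(Z):=\mathrm{Tr}_{L/\Q_p}\mathrm{trd}\Big(\alpha\big(\textstyle\sum_v\xi_v^*Z_v\big)^i\Big).\]
Then $\Psi(\xi)\in\mathrm{Sym}^i\fg$ is invariant, so its symmetrization $z$ lies in $Z(\fg)$. For $J\geq1$ put
\[\lambda_{v,J}:=\sum_{j=1}^J(-1)^{j-1}y_v^j/j,\qquad f_J:=\Psi\big((\lambda_{v,J})_v\big)\in\Q_p[\fg].\]
Choose $\sigma$ such that (\ref{gauss}) holds for all the $f_J$, and let $s=\sigma p^{-m}$.

In the distribution algebra we have $p^m\xi_v=\log(1+y_v^{(m)})$. By (\ref{compare}), $v_s(y_v^{(m)})\geq\min(\sigma,1/2)$, so this series converges uniformly in $m$. Hence $\liminf_mv_s(f_J^{(m)}-p^{im}z)$ tends to $\infty$ with $J$. By (\ref{casimir}), $v_s(p^{im}z)$ tends to $\infty$ with $m$. So (\ref{gauss}) gives $w_\sigma(f_J)\to\infty$.

The images of the $f_J$ in $W(\cO_C)[1/p]$ therefore tend to $0$ for one of the Gauss norms on $\bB_C$. They also converge to $\Psi((\log[\varepsilon_v])_v)$, which is thus zero. Varying $\alpha$, we get $\mathrm{trd}(\theta^i)=0$ for all $i\geq1$. Hence $\theta$ is nilpotent.
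\end{proof}

\section{Scholze's functor in the patched setting}\label{patchsec}

\subsection{The functor}\label{functor}

For a smooth $p$-power torsion representation $\pi$ of $G$, put $\cS^i(\pi):=H^i_{\text{\'et}}(\bP^{n-1}_{\mathbf C_p},\cF_\pi)$. These groups form a $\delta$-functor to representations of $W_L\times D^\times$, which commutes with filtered colimits and preserves admissibility \cite[\S\S3--4]{Sch}. For $M=\pi^\vee$ put $\cS_i(M):=\cS^i(\pi)^\vee$. For Banach and locally analytic representations, $\cS^i$ is defined by pro-\'etale cohomology. We use the following results.
\begin{itemize}
\item[(S1)] (\cite[\S8]{Sch}) Let $(\pi_N)$ be admissible smooth $\F_p$-representations of $G$, injective over $H$, such that $\dim\pi_N^K$ is bounded in $N$ for each compact open $K$. Let $\pi$ be the space of smooth vectors in an ultraproduct of the $\pi_N$. For each compact open $K'\subseteq D^\times$, the groups $H^i(\bP^{n-1}_{\mathbf C_p}/K',\cF_{\pi_N})$ have bounded order, and their ultraproduct is $H^i(\bP^{n-1}_{\mathbf C_p}/K',\cF_\pi)$.
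\item[(S2)] (\cite{Pas,DRC}) If $M$ is finitely generated over $\cO[[H]]$ and $\Pi=\Hom^{\mathrm{cont}}_\cO(M,E)$, then $\cS^i(\Pi)$ is the admissible Banach representation $\Hom_\cO^{\mathrm{cont}}(\cS_i(M),E)$.
\item[(S3)] (\cite[Theorem 1.8]{DRC}) For such $\Pi$, there is a natural isomorphism $\cS^i(\Pi^{\an})\cong\cS^i(\Pi)^{\an}$. By naturality it commutes with $W_L$.
\end{itemize}

\subsection{The patched module}

Let $F/F^+$ be a CM extension and $\bG$ the unitary group of a totally definite hermitian space of dimension $n$ over $F$. Let $U^p$ be a tame level and $\bar\rho:\Gal_F\to\GL_n(k)$ a representation automorphic of level $U^p$, with Hecke maximal ideal $\fm$.

\begin{hyp}\label{hyp}
\begin{itemize}
\item[(1)] $F/F^+$ is unramified and $\bG$ is quasi-split at all finite places, and $\zeta_p\notin F$.
\item[(2)] $U^p$ is hyperspecial at the inert places, and one of its factors is torsion-free.
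\item[(3)] $\bar\rho(\Gal_{F(\zeta_p)})$ is adequate; in particular $\bar\rho$ is absolutely irreducible.
\item[(4)] At some place $w\nmid p$ of $F$ where $\bar\rho$ is unramified, no two eigenvalues of $\bar\rho(\mathrm{Frob}_w)$, counted with multiplicity, have ratio $\mathrm Nw$.
\item[(5)] $F$ contains an imaginary quadratic field $F_0$ in which $p$ splits.
\end{itemize}
\end{hyp}

Conditions (1)--(3) are the Taylor--Wiles hypotheses. In \cite[\S2.3]{CEG}, (4) holds at the auxiliary place $v_1$.

Fix a place $\fp\mid p$ of $F^+$ with $F^+_\fp=L$, and a place of $F$ above it. Then $\bG(F_\fp^+)=G$. Put $\bar r:=\bar\rho|_{\Gal_L}$. At the other places above $p$, fix weights and potentially crystalline types, and let $W$ be a lattice in the corresponding locally algebraic representation. Let $\widehat S(U^\fp,W)_\fm$ be the Banach space of $p$-adic automorphic forms with these coefficients and infinite level at $\fp$.

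We recall the construction of \cite[\S2]{CEG} (see \cite[\S3.2]{BHS} for general $U^p$), written with an ultrafilter $\mathfrak F$ as in \cite[\S9]{Sch}. The diagonal argument of \cite{CEG} corresponds to an ultrafilter concentrated on the chosen subsequence.

For each $N\geq1$ there is a set of Taylor--Wiles primes, with a group $\Delta_N$ of diamond operators and a global deformation $\rho_N:\Gal_F\to\GL_n(R_N)$. There is also an $R_N[G]$-module $M_N$, projective over $\cO[\Delta_N][[\GL_n(\cO_L)]]$. It is a direct summand, cut out by Hecke operators away from $p$, of the completed homology of $\bG$ with coefficients $W$ at the Taylor--Wiles level. A superscript $\square$ means that the framing variables are adjoined. One has surjections $R_\infty\to R_N^\square$ and $S_\infty\to\cO[\Delta_N]^\square$, and a map $S_\infty\to R_\infty$. Here $S_\infty$ is a power series ring over $\cO$, and $R_\infty$ is a power series ring over the completed tensor product of the local lifting rings. The factor at $\fp$ is the unrestricted ring $R_{\bar r}^\square$, with universal lifting $\rho^\square$.

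Let $(P_N)$ be $R_N[[\Gamma]]$-modules, projective of bounded rank over $\cO[\Delta_N][[\Gamma]]$. Their \textit{patched module} is
\[\varprojlim\nolimits_{I,\Gamma'}\ \prod\nolimits_{\mathfrak F}\,(P_N^\square/I)_{\Gamma'},\]
where $I$ runs through the open ideals of $S_\infty$ and $\Gamma'$ through the open normal subgroups of $\Gamma$. It is an $R_\infty$-module, finite projective over $S_\infty[[\Gamma]]$. Let $M_\infty$ be the patched module of $(M_N)$, and $\Pi_\infty:=\Hom_\cO^{\mathrm{cont}}(M_\infty,E)$. By the numerology of \cite[\S2]{CEG} and the dimension of $R_{\bar r}^\square$ \cite{BIP}, the ring $R_\infty$ is equidimensional and
\begin{equation}\label{numerology}
\dim S_\infty+n^2d_L=\dim R_\infty+d.
\end{equation}

Fix a supercuspidal Bernstein component of $G$ and a $\GL_n(\cO_L)$-type $\sigma$ for it. Let $\sigma'$ be an irreducible $\cO_D^\times$-subrepresentation of the Jacquet--Langlands transfer of a member of this component. An irreducible smooth representation of $D^\times$ contains $\sigma'$ exactly when it is such a transfer.

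Let $R_{\bar r}^\square(V)$ be the potentially crystalline lifting ring \cite{Kis} with the inertial type of this component and the Hodge--Tate weights attached to $V$. By classical local-global compatibility, $R_{\bar r}^\square$ acts on $M_N^\square(\sigma\otimes V)$ through $R_{\bar r}^\square(V)$. The module $M_\infty(\sigma\otimes V)$ is maximal Cohen--Macaulay over the corresponding quotient of $R_\infty$, which is reduced. So $R_\infty$ acts on it through a reduced ring, faithfully (see \cite[Lemma 4.18]{CEG}).

\subsection{Finite level}\label{finite}

Let $\bG'$ be the inner form of $\bG$ which is $D^\times$ at $\fp$, has signature $(1,n-1)$ at one infinite place, and agrees with $\bG$ elsewhere. It is the unitary group of a division algebra over $F$. Let $\Sh$ be the tower of its Shimura varieties, which are projective of dimension $n-1$ over $F$.

By Hypothesis \ref{hyp} (5), the associated similitude group $\widetilde\bG'$ is one of the groups of \cite{HT}. The multiplication map $\bG'\times\mathrm{Res}_{F_0/\Q}\mathbb G_m\to\widetilde\bG'$ is a morphism of Shimura data. So $\Sh_{\overline F}$ is a union of components of the variety for $\widetilde\bG'$, and the two Galois actions differ by the central reciprocity character of the torus. This character accounts both for the similitude factor of the Rapoport--Zink space and for the character of $F_0$ which twists the Galois representations in \cite{HT}. The known results for $\widetilde\bG'$ thus take the following form for $\Sh$.
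\begin{itemize}
\item[(A)] $\Sh$ is uniformized at $\fp$ by the Drinfeld tower and the group $\bG$ (\cite[Theorem 6.50]{RZ}, \cite{Var}). Consequently $\cS_i$ sends the completed homology of $\bG$ to the completed homology of $\Sh_{\overline F}$ in degree $i$, compatibly with $W_L\times D^\times$ and the Hecke operators away from $\fp$ (\cite[Theorem 6.2]{Sch}, \cite[Theorem 1.1]{Liu}).
\item[(B)] At all small levels, $H^i(\Sh_{\overline F},k)_\fm=0$ for $i\neq n-1$ \cite[Th\'eor\`eme 4.7]{Boy}. This uses Hypothesis \ref{hyp} (4). By Chebotarev's theorem $w$ can be taken of degree one and prime to the level.
\item[(C)] Let $\pi'$ be a representation of $\bG'(\mathbf A^\infty_{F^+})$ in the $\fm$-part of $H^{n-1}(\Sh_{\overline F})$, with algebraic coefficients, and let $\rho$ be its Galois representation. The dual of the multiplicity space of $\pi'$ has semisimplification a multiple of $\rho^\natural$ (\cite[Theorem 1]{Kot}, \cite[\S VII.1]{HT}). This fixes the Tate twist $\rho^\natural$ of $\rho$ or of its dual.
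\item[(D)] If $\pi'_\fp$ is the transfer of a supercuspidal representation $\pi_\fp$, this multiplicity space has dimension $n\,m_\bG(\pi_\fp\otimes\pi'^\fp)$, where $m_\bG$ is the automorphic multiplicity for $\bG$ in the same weight. Indeed, the dimension can be computed with $\ell$-adic coefficients, $\ell\neq p$. It is then given by the Hochschild--Serre spectral sequence of (A) and the cohomology of the Drinfeld tower (\cite{Har}, \cite[Th\'eor\`eme A]{Dat}).
\end{itemize}
In (A) we identify $G$ with the group acting on the Drinfeld tower through the uniformization. Another convention would only compose $\cS^i$ with $g\mapsto{}^tg^{-1}$.

\begin{pro}\label{level}
Put $P_N:=\cS_{n-1}(M_N)$.
\begin{itemize}
\item[(1)] $\cS_i(M_N)=0$ for $i\neq n-1$, and $P_N$ is finite projective over $\cO[\Delta_N][[\cO_D^\times]]$.
\item[(2)] For every $V$, the modules $M_N(\sigma\otimes V)$ and $P_N(\sigma'\otimes V)$ have the same annihilator in $R_N$.
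\item[(3)] The action of $R_N$ on $P_N$ extends to an action of $\mathrm M_n(R_N)$ commuting with $D^\times$, such that $W_L$ acts through $\rho_N^\natural$.
\end{itemize}
\end{pro}
\begin{proof}
The completed homology of $\Sh$ at infinite level at $p$ is computed by a perfect complex over the Iwasawa algebra of the product of $\Delta_N$ with the level group at $p$. By (B), its $\fm$-part is a projective module in degree $n-1$. Take coinvariants with coefficients $W$ and the summand at the Taylor--Wiles primes. Then (A) gives (1).

The two modules in (2) are $\cO$-free and become semisimple over the Hecke algebra after inverting $p$. By (D) they contain the same eigensystems. As $R_N$ acts through the Hecke algebra, (2) follows.

The representations $\pi_\fp\otimes\pi'^\fp$ which contribute here have cuspidal base change and are unramified at the inert places. So they have $m_\bG=1$ \cite[Th\'eor\`emes 5.4 and 5.9]{Lab}. By (C) and (D), the dual multiplicity space is then isomorphic to the irreducible representation $\rho^\natural$. By Nakayama's lemma, $\rho_N^\natural:R_N[\Gal_F]\to\mathrm M_n(R_N)$ is surjective. We have just seen that its kernel kills $P_N(\sigma'\otimes V)$ for all $V$. By Lemma \ref{capture} it kills $P_N$, which proves (3).
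\end{proof}

\subsection{Passage to the limit}

\begin{pro}\label{patched}
Put $P_\infty:=\cS_{n-1}(M_\infty)$.
\begin{itemize}
\item[(1)] $\cS_i(M_\infty)=0$ for $i\neq n-1$, and $P_\infty$ is the patched module of $(P_N)$.
\item[(2)] $P_\infty\cong(\rho^\square)^\natural\otimes_{R_\infty}N_\infty$ for an $R_\infty[D^\times]$-module $N_\infty$ with trivial action of $W_L$.
\item[(3)] $\Ann_{R_\infty}P_\infty\subseteq\Ann_{R_\infty}M_\infty$.
\item[(4)] $M_\infty/\fm_{R_\infty}$ and $P_\infty/\fm_{R_\infty}$ have dimension at most $d$.
\end{itemize}
\end{pro}
\begin{proof}
(1) Let $I\subseteq S_\infty$ be open and $N$ large. Both $M_N$ and $P_N$ are flat over $\cO[\Delta_N]$. So $\cS_i(M_N^\square/I)$ is $P_N^\square/I$ for $i=n-1$, and zero otherwise. By projectivity, for $K'\subseteq\cO_D^\times$ the cohomology of $(M_N^\square/I)^\vee$ on $\bP^{n-1}_{\mathbf C_p}/K'$ is concentrated in degree $n-1$, where it is dual to $(P_N^\square/I)_{K'}$.

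A composition series of $S_\infty/I$ filters the representations $(M_N^\square/I)^\vee$, uniformly in $N$, with graded pieces $(M_N^\square/\fm_{S_\infty})^\vee$. These satisfy the hypotheses of (S1). By d\'evissage the conclusion of (S1) holds for the $(M_N^\square/I)^\vee$, whose smooth ultraproduct is $(M_\infty/I)^\vee$. In particular the ranks of the $P_N$ are bounded. Passing to the limit over $K'$ and $I$ gives (1).

(2) The algebra $\mathrm M_n(R_\infty)$ acts on each $P_N^\square$ through $\mathrm M_n(R_N^\square)$. If we use the framing at $\fp$, an element $g\in W_L$ acts as the matrix $(\rho^\square)^\natural(g)$, which is independent of $N$. The same therefore holds on $P_\infty$, and (2) is Morita equivalence.

(3) Let $f$ kill $P_\infty$, and fix $V$. Some power $f^a$ lies in the Fitting ideal of $P_\infty(\sigma'\otimes V)$ over $R_\infty$. Fix $j$. For $\mathfrak F$-almost all $N$, the modules $P_N^\square(\sigma'\otimes V)$ and $M_N^\square(\sigma\otimes V)$ agree with their patched versions modulo $\fm_{R_\infty}^j$. Fitting ideals commute with base change and are contained in annihilators. By Proposition \ref{level} (2), $f^a$ thus kills $M_\infty(\sigma\otimes V)/\fm_{R_\infty}^j$. As $j$ is arbitrary, $f^a$ kills $M_\infty(\sigma\otimes V)$. By reducedness so does $f$, and Lemma \ref{capture} shows that $f$ kills $M_\infty$.

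(4) We argue as in \cite{DPS1}. The Sen polynomial of $\rho^\square$ and the Harish-Chandra isomorphism define a map $\chi:Z(\fg)\to\cO((\Spf R_{\bar r}^\square)^{\rig})$. On the reduced space $(\Spf R_{\bar r}^\square(V))^{\rig}$ it is constant, equal to the character through which $Z(\fg)$ acts on the dual of $V$. By (1) and Proposition \ref{level} (2), $R_{\bar r}^\square$ acts through $R_{\bar r}^\square(V)$ on both $M_\infty(\sigma\otimes V)$ and $P_\infty(\sigma'\otimes V)$. Lemma \ref{capture} shows that $z-\chi(z)$ kills $M_\infty^{\rig}$ and $P_\infty^{\rig}$ for all $z\in Z(\fg)$. Now apply Theorem \ref{bound} with a surjection $Q\to R_\infty$.
\end{proof}

\section{Local-global compatibility}

We keep Hypothesis \ref{hyp}.

\subsection{Main theorem}

\begin{thm}\label{main}
Let $x\in\fX_\infty(E)$ be a smooth point with $\Pi_x\neq0$. Let $J_x$ be the admissible Banach representation of $D^\times$ dual to $N_\infty\otimes_{R_\infty}k(x)$. Then $J_x\neq0$, and
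\begin{equation}\label{formula}
\cS^{n-1}(\Pi_x)\cong(\rho_x^\natural)^*\otimes_EJ_x,\qquad\cS^{n-1}(\Pi_x^{\an})\cong(\rho_x^\natural)^*\otimes_EJ_x^{\an},
\end{equation}
where $*$ denotes the dual. Moreover, $\Pi_x^{\an}$ determines $\rho_x$.
\end{thm}

The dual appears because $\natural$ was normalized in Section \ref{finite} through homology. In the introduction it was absorbed in the notation.

\begin{proof}
\textit{Non-vanishing.} Since $\Pi_x\neq0$, the ideal $\fm_x$ contains $\Ann M_\infty$, hence $\Ann P_\infty$ by Proposition \ref{patched} (3). By (\ref{numerology}) and Proposition \ref{patched} (4), Proposition \ref{support} applies to $P_\infty$. So $P_\infty\otimes k(x)\neq0$, and $J_x\neq0$.

\smallskip\noindent\textit{Specialization.} Put $\fq:=\fm_x\cap R_\infty$ and $e:=\dim R_\infty-1$. The local ring $(R_\infty)_\fq$ is regular of dimension $e$, so there are $t_1,\dots,t_e\in\fq$ generating its maximal ideal. We may alter each $t_i$ by an element of $\fq^2$. A non-maximal prime containing $\varpi$ does not contain $\fq$. By prime avoidance, we can therefore arrange that $\varpi,t_1,\dots,t_e$ is a system of parameters of $R_\infty$. Write $\mathfrak t:=(t_1,\dots,t_e)$. Then $R_\infty/\mathfrak t$ is finite over $\cO$, and $k(x)$ is a direct factor of $(R_\infty/\mathfrak t)[1/p]$.

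By Proposition \ref{patched} (4), (\ref{krull}) and (\ref{numerology}),
\[\dim M_\infty/\mathfrak t\leq d+1=\dim M_\infty-e.\]
So $t_1,\dots,t_e$ is $M_\infty$-regular by Lemma \ref{regular}. Start from Proposition \ref{patched} (1) and use the long exact sequences for $t_1,\dots,t_e$ in turn. This gives $\cS_i(M_\infty/\mathfrak t)=0$ for $i<n-1$, and $\cS_{n-1}(M_\infty/\mathfrak t)=P_\infty/\mathfrak t$. Inverting $p$ and projecting to the factor $k(x)$, we obtain
\[\cS_{n-1}(M_\infty/\fq)[1/p]\cong P_\infty\otimes k(x)\cong\rho_x^\natural\otimes_E\big(N_\infty\otimes k(x)\big).\]
Now (\ref{formula}) follows from (S2) and (S3).

\smallskip\noindent\textit{Recovering $\rho_x$.} Let $x'$ be a second smooth point with $\Pi_{x'}^{\an}\cong\Pi_x^{\an}$. By (\ref{formula}),
\[(\rho_x^\natural)^*\otimes J_x^{\an}\cong(\rho_{x'}^\natural)^*\otimes J_{x'}^{\an}\]
as representations of $W_L\times D^\times$. For a finite-dimensional representation $\tau$ of $W_L$, let $a(\tau):=\dim\Hom_{W_L}(\tau,(\rho_x^\natural)^*)$, and define $a'(\tau)$ likewise. Forgetting $W_L$, or applying $\Hom_{W_L}(\tau,-)$, we get
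\[(J_x^{\an})^{\oplus n}\cong(J_{x'}^{\an})^{\oplus n},\qquad(J_x^{\an})^{\oplus a(\tau)}\cong(J_{x'}^{\an})^{\oplus a'(\tau)}.\]
By \cite{ST}, the dual of $J_x^{\an}$ is a non-zero coadmissible module. So its base change to the noetherian Banach algebra $D_r(H,E)$ is finitely generated, and non-zero for $r$ close to $1$. Let $u>0$ be the uniform (Goldie) dimension of this base change, and $u'$ the analogous number for $x'$. Uniform dimension is finite for noetherian modules and additive on direct sums. The first isomorphism gives $u=u'$, and the second then gives $a(\tau)=a'(\tau)$.

By a theorem of Auslander (see \cite{Bon}), a finite-dimensional module $\rho$ is determined up to isomorphism by the numbers $\dim\Hom(\tau,\rho)$. Thus $\rho_x^\natural\cong\rho_{x'}^\natural$ on $W_L$. Since $W_L$ is dense in $\Gal_L$, we get $\rho_x\cong\rho_{x'}$.
\end{proof}

\subsection{Semistable and automorphic points}

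\begin{cor}\label{semistable}
Suppose that the global data are as in \cite[\S2]{CEG} and satisfy Hypothesis \ref{hyp} (5). Let $\Pi_x\neq0$. If $\Hom_{\Gal_L}(\rho_x,\rho_x(1))=0$, then $\Pi_x^{\an}$ determines $\rho_x$. This condition holds if $L=\Q_p$ and $\rho_x$ is generic semistable in the sense of \cite{He}.
\end{cor}
\begin{proof}
Here $\fX_\infty$ is the product of $(\Spf R_{\bar r}^\square)^{\rig}$, an open polydisc, and generic fibres of potentially crystalline lifting rings. The latter are smooth \cite[Theorem 3.3.8]{Kis}. The first factor is smooth at $\rho_x$, because $H^2(\Gal_L,\mathrm{ad}\,\rho_x)$ is dual to $\Hom_{\Gal_L}(\rho_x,\rho_x(1))$. So Theorem \ref{main} applies.

For the last assertion, $D_{\mathrm{st}}(\rho_x)$ has a basis $e_{i,j}$, for $1\leq i\leq s$ and $1\leq j\leq l_i$, with $\varphi e_{i,j}=\alpha_ip^{j-1}e_{i,j}$ and $Ne_{i,j}=e_{i,j-1}$. Genericity says that no $\alpha_ip^{l_i}$ is an eigenvalue of $\varphi$. A map $\rho_x\to\rho_x(1)$ gives an endomorphism $f$ of $D_{\mathrm{st}}(\rho_x)$ with $\varphi f=pf\varphi$ and $Nf=fN$. The first relation forces $f(e_{i,l_i})=0$, and the second then gives $f=0$.
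\end{proof}

\begin{cor}\label{global}
Let $\rho:\Gal_F\to\GL_n(E)$ be attached to an automorphic representation of $\bG$ which contributes to the locally algebraic vectors of $\widehat S(U^\fp,W)_\fm$. Then $\widehat S(U^\fp,W)[\fm_\rho]^{\an}$ determines $\rho|_{\Gal_L}$.
\end{cor}
\begin{proof}
The quotient of $M_\infty$ by the augmentation ideal of $S_\infty$ is dual to $\widehat S(U^\fp,W)_\fm$. So the eigenspace is $\Pi_x$ for the point $x$ defined by $\rho$. The Weil--Deligne representations of $\rho$ at all finite places are pure \cite{Car}. Hence no local restriction of $\rho$ has a non-zero map to its Tate twist, and the unrestricted lifting rings are smooth at $\rho$. The potentially crystalline ones are smooth at $\rho$ by \cite{Kis}. So $x$ is smooth, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ber} V. Berkovich, \textit{Spectral theory and analytic geometry over non-Archimedean fields}, AMS, 1990.
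\bibitem{BIP} G. B\"ockle, A. Iyengar, V. Pa\v{s}k\=unas, On local Galois deformation rings, Forum Math. Pi 11 (2023).
\bibitem{Bon} K. Bongartz, A generalization of a theorem of M. Auslander, Bull. London Math. Soc. 21 (1989).
\bibitem{Boy} P. Boyer, Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor, arXiv:1503.03303.
\bibitem{BD20} C. Breuil, Y. Ding, Higher $\mathcal L$-invariants for $\GL_3(\Q_p)$ and local-global compatibility, Camb. J. Math. 8 (2020).
\bibitem{BD25} C. Breuil, Y. Ding, Hodge filtration and crystalline representations of $\GL_n$, arXiv:2512.12153.
\bibitem{BHS} C. Breuil, E. Hellmann, B. Schraen, Une interpr\'etation modulaire de la vari\'et\'e trianguline, Math. Ann. 367 (2017).
\bibitem{Car} A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. 161 (2012); Monodromy and local-global compatibility for $l=p$, Algebra Number Theory 8 (2014).
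\bibitem{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas, S. W. Shin, Patching and the $p$-adic local Langlands correspondence, Camb. J. Math. 4 (2016).
\bibitem{CL} P.-H. Chaudouard, G. Laumon, Un th\'eor\`eme du support pour la fibration de Hitchin, Ann. Inst. Fourier 66 (2016).
\bibitem{Dat} J.-F. Dat, Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques, Invent. Math. 169 (2007).
\bibitem{Ding} Y. Ding, $p$-adic Hodge parameters in the crystabelline representations of $\GL_n$, arXiv:2407.21237.
\bibitem{DPS1} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, Infinitesimal characters in arithmetic families of Galois representations, arXiv:2012.01041.
\bibitem{DPS2} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence, arXiv:2201.12922.
\bibitem{DRC} G. Dospinescu, J. E. Rodr\'iguez Camargo, A Jacquet--Langlands functor for $p$-adic locally analytic representations, arXiv:2411.17082.
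\bibitem{EP} M. Emerton, V. Pa\v{s}k\=unas, On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras, J. \'Ec. polytech. Math. 7 (2020).
\bibitem{FF} L. Fargues, J.-M. Fontaine, \textit{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem{GN} T. Gee, J. Newton, Patching and the completed homology of locally symmetric spaces, J. Inst. Math. Jussieu 21 (2022).
\bibitem{Har} M. Harris, Supercuspidal representations in the cohomology of Drinfel'd upper half spaces; elaboration of Carayol's program, Invent. Math. 129 (1997).
\bibitem{HT} M. Harris, R. Taylor, \textit{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.
\bibitem{He} Y. He, Towards the $p$-adic Hodge parameters in semistable representations of $\GL_n(\Q_p)$, arXiv:2604.01846.
\bibitem{He2} Y. He, Toward the $p$-adic Hodge parameters in the potentially crystalline representations of $\GL_n$, arXiv:2602.21063.
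\bibitem{Kis} M. Kisin, Potentially semi-stable deformation rings, J. Amer. Math. Soc. 21 (2008).
\bibitem{Kot} R. Kottwitz, On the $\lambda$-adic representations associated to some simple Shimura varieties, Invent. Math. 108 (1992).
\bibitem{Lab} J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in \textit{On the stabilization of the trace formula}, Int. Press, 2011.
\bibitem{LB} A.-C. Le Bras, Espaces de Banach--Colmez et faisceaux coh\'erents sur la courbe de Fargues--Fontaine, Duke Math. J. 167 (2018).
\bibitem{LvO} H. Li, F. van Oystaeyen, \textit{Zariskian filtrations}, Kluwer, 1996.
\bibitem{Liu} K. Liu, Local-global compatibility of mod $p$ Langlands program for certain Shimura varieties, arXiv:2106.10674.
\bibitem{LQ} K. Liu, Z. Qian, A note on mod-$p$ local-global compatibility via Scholze's functor, arXiv:2111.11137.
\bibitem{Pas} V. Pa\v{s}k\=unas, On some consequences of a theorem of J. Ludwig, J. Inst. Math. Jussieu 21 (2022).
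\bibitem{Qian} Z. Qian, On $\mathrm{Ext}^\bullet$ between locally analytic generalized Steinberg with applications, arXiv:2512.24279.
\bibitem{RZ} M. Rapoport, T. Zink, \textit{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.
\bibitem{Rees} D. Rees, Izumi's theorem, in \textit{Commutative algebra (Berkeley, 1987)}, MSRI Publ. 15, 1989.
\bibitem{ST} P. Schneider, J. Teitelbaum, Algebras of $p$-adic distributions and admissible representations, Invent. Math. 153 (2003).
\bibitem{Sch} P. Scholze, On the $p$-adic cohomology of the Lubin--Tate tower, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{Sor} R. Sorgdrager, Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units, arXiv:2602.08856.
\bibitem{Var} Y. Varshavsky, $p$-adic uniformization of unitary Shimura varieties, Publ. Math. IH\'ES 87 (1998).
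\end{thebibliography}
\end{document}
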